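\documentclass[12pt,a4paper]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tr}{\mathrm{trace}}
\newcommand{\dg}{\mathfrak{d}}
\newcommand{\dd}{\mathrm{d}}

\title{Sharp asymptotic bounds for eigenvalue multiplicities
and the maximal degeneracy of real projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $m_k$ be the multiplicity of the $k$-th distinct Laplace eigenvalue of a closed Riemannian
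$n$-manifold. We prove that for every $n\ge 2$ the sequence $(m_k)$, with no knowledge of the eigenvalues
themselves, determines the round $\RP^n$ up to scale. This settles the real projective case of the
problem of Yau and Zelditch on maximally degenerate Laplacians. The proof goes through a sharp inequality:
in all odd dimensions, and in dimensions two and four, every other manifold satisfies
$m_k\le (1/2+o(1))\,m_k(\RP^n)$. In the remaining dimensions the same holds, except possibly for
manifolds covered by a cohomology projective space. In odd dimensions, a manifold whose multiplicities
exceed those of the round sphere by a fixed factor infinitely often has constant curvature.
\end{abstract}

\section{Introduction}

Let $(M,g)$ be a closed and connected $\mathcal{C}^\infty$ Riemannian manifold, of dimension $n\ge 2$, not
necessarily orientable. Let $\Delta$ be its non-negative Laplacian on functions, and let
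$$
0=\Lambda_0<\Lambda_1<\Lambda_2<\cdots
$$
be the \emph{distinct} eigenvalues of $\Delta$. We shall write $m_k=m_k(M,g)$ for the multiplicity of
$\Lambda_k$. The sequence $(m_k)$ does not change when $g$ is rescaled. For the round sphere it is
\begin{equation}
\label{eqn:sk}
s_k=\frac{(2k+n-1)\,(k+n-2)!}{k!\,(n-1)!}=\frac{2}{(n-1)!}\left(k+\frac{n-1}{2}\right)^{n-1}+O\left(k^{n-3}\right),
\end{equation}
and for the round projective space $\RP^n$ it is $s_{2k}\sim 2^{n-1}s_k$.

The subject of this paper is how fast $m_k$ can grow, and which metrics attain the fastest growth.
The question is an asymptotic one, since for $n\ge 3$ finitely many positive eigenvalues may be prescribed at
will, together with their multiplicities \cite{cdv2}. Yau asked whether the multiplicities
$1,3,5,\ldots$ characterize the round $2$-sphere (\cite{yau}; see \cite{z2}). Zelditch \cite{z1} posed
the problem for all compact rank one symmetric spaces, under the name of \emph{maximal degeneracy}. He showed
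that a maximally degenerate metric has all its geodesics closed, and he settled some two-dimensional cases.

More is known when the eigenvalues are given along with their multiplicities. Heat invariants show
that the round $S^n$ and $\RP^n$ are determined by their spectrum for $n\le 6$ \cite{t}. Very recently, $\RP^n$
was shown to be determined by its spectrum in every dimension \cite{rp}, and $\CP^m$ to be determined by its
spectrum among K\"{a}hler manifolds \cite{lx}. Both of these papers draw on the theory of manifolds all of
whose geodesics are closed, and so shall we. However, the multiplicities do not tell us the volume, the
total scalar curvature or the period of the geodesic flow, nor do they confine the frequencies beforehand
to an arithmetic progression.

Two definitions are needed to state our results.

\begin{defn}
\label{defn:degeneracy}
The \emph{degeneracy} of $(M,g)$ is
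$$
\dg(M)=\limsup_{k\rightarrow+\infty}\frac{m_k}{s_k}.
$$
\end{defn}

Thus $\dg(S^n)=1$ and $\dg(\RP^n)=2^{n-1}$ for the round metrics. A lower bound on $\dg(M)$ involves only a
subsequence of the multiplicities, which may be arbitrarily sparse.

Let $\pi:X\rightarrow M$ be the unit tangent bundle and $\phi_t:X\rightarrow X$ the geodesic flow. One
calls $M$ a \emph{Besse manifold} if all its geodesics are closed. By a theorem of Wadsley \cite{wa}, there is
then a least $T>0$ with $\phi_T=\mathrm{id}$, which we shall call the \emph{period} of $M$. Some geodesics may
close up earlier. If none does, $M$ is a \emph{Zoll manifold}.

\begin{defn}
\label{defn:weinstein}
The \emph{Weinstein number} of a Besse manifold of period $T$ is
$$
w(M)=\left(\frac{2\pi}{T}\right)^n\frac{\vol(M)}{\vol(S^n)},
$$
where $S^n$ is the unit sphere (see \cite{we1}, \cite{we2}).
\end{defn}

Our first step reduces the growth of multiplicities to geometry.

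\begin{thm}
\label{thm:dichotomy}
If $M$ is not a Besse manifold, then $\dg(M)=0$. If $M$ is a Besse manifold, then $\dg(M)\le w(M)$.
\end{thm}

The first assertion is a variant of the spectral criteria for periodicity in \cite{he}, \cite{z1} and \cite{hpt},
and the whole statement follows quickly from the trace formula. The next Theorem describes the manifolds that are
more degenerate than the sphere.

\begin{thm}
\label{thm:rigidity}
Suppose that $\dg(M)>1$. Then one of the following holds:
\begin{enumerate}
\item $M$ has constant positive curvature, $\pi_1(M)$ has even order, and
$$\dg(M)=\frac{2^n}{|\pi_1(M)|};$$
\item $n\ge 4$ is even, and the universal cover of $M$ is a Besse manifold with the integral cohomology ring of
$\CP^{n/2}$, of $\mathbb{HP}^{n/4}$ with $n\ge 8$, or of the Cayley plane. If $n=4$, then
$\dg(M)\le 3$.
\end{enumerate}
\end{thm}

In particular, every metric on $S^n$ satisfies $\dg\le 1$, and in odd dimensions $\dg(M)>1$ forces constant
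curvature. The value $3$ is attained by the Fubini--Study metric on $\CP^2$, for which $m_k=(k+1)^3$.
Since $\RP^n$ is the only spherical space form with fundamental group of order two, we obtain at once:

\begin{cor}
\label{cor:gap}
Suppose that $n$ is odd, or that $n\le 4$, or that the universal cover of $M$ does not have one of the cohomology
rings listed in case 2 of Theorem \ref{thm:rigidity}. Then either $M$ is homothetic to the round $\RP^n$, or
$$
\limsup_{k\rightarrow+\infty}\frac{m_k(M)}{m_k(\RP^n)}\le \frac{1}{2}.
$$
\end{cor}

The constant $1/2$ is attained by $S^2$, and by the lens spaces $S^n/\Z_4$ for all odd $n$. One may also read
the Corollary as saying that $\RP^n$ has the fewest distinct eigenvalues. Indeed, let $D(N)$ be the number of
distinct values among the first $N$ eigenvalues, counted with multiplicity. Then $N\le \sum_{k<D(N)}m_k$, whence:

\begin{cor}
\label{cor:distinct}
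Under the hypothesis of Corollary \ref{cor:gap},
$$
\liminf_{N\rightarrow+\infty}\frac{D(N)}{(n!\,N)^{1/n}}\ge \frac12,
$$
with equality if and only if $M$ is homothetic to the round $\RP^n$.
\end{cor}

Case 2 of Theorem \ref{thm:rigidity} can be detected by the second term in the asymptotics of $m_k$. This leads
to the solution of the maximal degeneracy problem for $\RP^n$, with no restriction on $n$ or on the topology of $M$.

\begin{thm}
\label{thm:projective}
Let $M$ be a closed connected Riemannian manifold of dimension $n\ge 2$, and suppose that
$$
m_k(M)=m_k(\RP^n)+o\left(k^{n-2}\right)\qquad (k\rightarrow+\infty).
$$
Then $M$ is homothetic to the round $\RP^n$.
\end{thm}

Theorem \ref{thm:projective} contains the determination of $\RP^n$ by its spectrum on functions, since the
spectrum gives the dimension and the scale.

On the geometric side we use the theorems of Gromoll and Grove \cite{gg} and of Radeschi and Wilking \cite{rw},
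by which a Besse sphere of dimension $n\neq 3$ is Zoll. The final step towards constant curvature follows the
classical solution of the Blaschke problem for spheres; compare the theorem of Lin and Schmidt \cite{ls} on
Besse metrics on $\RP^n$, $n\neq 3$. To cover $n=3$ as well, we extend Yang's computation of the volume
\cite{ya} to odd-dimensional Besse spheres that need not be Zoll (Lemma \ref{lem:odd}). We then show that a short
geodesic would make the volume too small.

Let us finally delimit the scope of these results. For even $n\ge 6$, in case 2 of Theorem \ref{thm:rigidity}
we prove only the bound $\dg(M)\le w(M)$, and we do not estimate $w(M)$. This is the reason for the hypothesis in
Corollaries \ref{cor:gap} and \ref{cor:distinct}. Nor do we decide whether the multiplicities $s_k$
characterize the round sphere.

\section{Preliminaries}

\subsection{Smoothed spectral projectors}

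Let $A=\sqrt{\Delta}$. For $\chi\in \mathcal{C}^\infty_0(\R)$ set
$\widehat{\chi}(s)=\int e^{-ist}\chi(t)\,\dd t$, so that
$$
\widehat{\chi}(\mu-A)=\int_{-\infty}^{+\infty}e^{-i\mu t}\,\chi(t)\,e^{itA}\,\dd t.
$$
We identify $X$ with the unit cosphere bundle, and give it the Liouville measure, of total mass
$\vol(X)=\vol(M)\,\vol(S^{n-1})$. We shall use the following classical facts (\cite{h1}, \cite{dg}, and
\S 29.1 of \cite{h2}).

\begin{prop}
\label{prop:trace}
As $\mu\rightarrow+\infty$:
\begin{enumerate}
\item The number of eigenvalues of $A$ in $[\mu,\mu+1]$, counted with multiplicity, is $O(\mu^{n-1})$.
\item Let $P$ be a classical pseudodifferential operator of order zero, with principal symbol $\sigma_P$. Suppose that
$\phi_t(z)\neq z$ whenever $0\neq t\in \mathrm{supp}(\chi)$ and $z\in X$ lies in the microsupport of $P$. Then
\begin{equation}
\label{eqn:trace}
\tr\big(P\,\widehat{\chi}(\mu-A)\,P^*\big)=\chi(0)\left(\frac{\mu}{2\pi}\right)^{n-1}\int_X|\sigma_P|^2
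+o\left(\mu^{n-1}\right).
\end{equation}
\item Suppose that $\phi_t$ has fixed points for only finitely many non-zero $t\in\mathrm{supp}(\chi)$, and that for
each of these the fixed locus is a union of clean submanifolds of positive codimension. Then
(\ref{eqn:trace}) holds for $P=\mathrm{id}$.
\end{enumerate}
\end{prop}

In part 3, a clean fixed manifold of dimension $d$ contributes $O(\mu^{(d-1)/2})$ to the trace, by \cite{dg}.

\subsection{Periods and conjugate points}
\label{sctn:periods}

Let $M$ be a Besse manifold of period $T$. The circle $S^1=\R/T\Z$ acts effectively on $X$ through
$\phi_t$, with finite stabilizers. The reversal $\iota:X\rightarrow X$, $v\mapsto -v$, satisfies
$\iota\circ\phi_t=\phi_{-t}\circ \iota$. No orbit is its own reverse, since $\phi_t(v)=-v$ would make
$\phi_{t/2}(v)$ a fixed point of $\iota$.

As $\phi_T=\mathrm{id}$, all normal Jacobi fields are $T$-periodic. Let $\alpha=\alpha(M)$ be the number of
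times in $(0,T]$ conjugate to $0$ along a unit speed geodesic, counted with multiplicity. This is the Maslov index of
a loop of Lagrangian subspaces, and so it is the same for all geodesics. The time $T$ has multiplicity $n-1$, and every
interval $(t,t+T]$ with $t\ge 0$ contains exactly $\alpha$ conjugate times.

\begin{lem}
\label{lem:parity}
If $M$ is orientable, then $\alpha$ is even.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:parity}]
In a parallel orthonormal frame of the normal spaces along a geodesic, let $J(t)$ be the matrix Jacobi field with
$J(0)=0$ and $J'(0)=I$. At a conjugate time, $\det J$ vanishes to order equal to the multiplicity. Hence
$\det J(T+s)$ has sign $(-1)^\alpha$ for small $s>0$. On the other hand, by periodicity
$J(T+s)=O^{-1}J(s)$, where $O$ is the holonomy of the normal bundle, and $\det O=1$.
\end{proof}

We collect the results on Besse manifolds that will be needed. Let $\mathcal{L}N$ denote the free loop
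space of a manifold $N$, and view $N\subseteq \mathcal{L}N$ as the set of constant loops.

\begin{prop}
\label{prop:besse}
Let $N$ be a simply connected Besse manifold, of dimension $n\ge 2$.
\begin{enumerate}
\item $N$ has the integral cohomology ring of a sphere, of a complex or quaternionic projective space, or of the Cayley
plane.
\item If $N$ is a homotopy sphere and $n\neq 3$, then $N$ is Zoll.
\item The energy is a Morse--Bott function on $\mathcal{L}N$, and it is perfect for
$H^*_{S^1}(\mathcal{L}N,N;\Q)$. If $N$ is spin, all its negative bundles are orientable.
\end{enumerate}
\end{prop}

Part 1 is due to Bott, Samelson and McCleary (Theorem 7.37 of \cite{be}, and \cite{mc}). Part 2 is
proved in \cite{gg} for $n=2$, and in \cite{rw} for $n\ge 4$, where homotopy spheres are topological spheres.
For part 3 see \cite{rw}. All three statements may be found in the introduction of \cite{rw}.

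\begin{lem}
\label{lem:cover}
Let $M$ be a Besse manifold of period $T$. Then its universal cover $N$ is a closed Besse manifold, and one of the
following holds:
\begin{description}
\item[A)] $N$ has period $T$. In this case $\alpha(M)=\alpha(N)$ is even, and $w(M)=w(N)/|\pi_1(M)|$.
\item[B)] $N$ has period $2T$, and its geodesic flow at time $T$ is $\dd\sigma$, for a deck transformation $\sigma$ of
order two. In this case $N$ is a homotopy sphere, and $w(M)=2^n\,w(N)/|\pi_1(M)|$.
\end{description}
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:cover}]
The unit tangent bundle $X_N$ of $N$ is a connected regular cover of $X$. The time $T$ map of its geodesic flow covers
the identity, and so equals $\dd\sigma$ for a deck transformation $\sigma$. Conjugation by $\iota$ fixes
$\dd\sigma$ and inverts the flow, so $\sigma^2=\mathrm{id}$. Thus all geodesics of $N$ are $2T$-periodic, and $N$ is compact.
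Its period is $T$ if $\sigma=\mathrm{id}$, and $2T$ otherwise. The formulae for $w(M)$ follow, and the statement on
$\alpha$ follows from Lemma \ref{lem:parity}.

Suppose that $\sigma\neq \mathrm{id}$ and that $N$ is not a homotopy sphere. By Proposition \ref{prop:besse},
$H^*(N;\Q)$ is generated by one class, of even degree less than $n$. In such degrees the pull-back to $X_N$ is
injective. Since $\dd\sigma$ is homotopic to the identity of $X_N$, $\sigma$ acts trivially on $H^*(N;\Q)$. Its Lefschetz
number is then positive, which is impossible as $\sigma$ has no fixed point.
\end{proof}

\subsection{Eigenvalue clusters}
\label{sctn:clusters}

Let $M$ be a Besse manifold, rescaled so that $T=2\pi$, and set $a=\alpha/4$. By \cite{we3} and \cite{cdv1}, there is
$C>0$ such that every eigenvalue of $\Delta$ lies in one of the intervals
\begin{equation}
\label{eqn:clusters}
\left[(l+a)^2-C,\,(l+a)^2+C\right]\qquad (l=0,1,2,\ldots).
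\end{equation}
These are disjoint for $l\gg 0$. We shall call the eigenvalues in the $l$-th interval the $l$-th \emph{cluster}, and
write $d_l$ for their number, counted with multiplicity. Recall also the identity
\begin{equation}
\label{eqn:spheres}
(n-1)!\,\vol(S^n)\,\vol(S^{n-1})=2\,(2\pi)^n.
\end{equation}

\begin{lem}
\label{lem:cluster size}
As $l\rightarrow+\infty$, we have $d_l\sim 2\,w(M)\,l^{n-1}/(n-1)!$.
\end{lem}

This is well known. We include the argument because short geodesics are allowed.

\begin{proof}[Proof of Lemma \ref{lem:cluster size}]
Choose $\chi\in \mathcal{C}^\infty_0\big((-2\pi,2\pi)\big)$ with $\sum_{j\in\Z}\chi(t+2\pi j)=1/2\pi$. Then
$\chi(0)=1/2\pi$, $\widehat{\chi}(0)=1$, and $\widehat{\chi}$ vanishes at all other integers. If $\nu^2$ belongs to
the $l'$-th cluster, then $\nu=l'+a+O\big(1/(1+l')\big)$. Hence for every $K>0$
$$
\widehat{\chi}(l+a-\nu)=\delta_{ll'}+O\left((1+l')^{-1}\,(1+|l-l'|)^{-K}\right).
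$$
By part 1 of Proposition \ref{prop:trace}, it follows that
$$
\tr\,\widehat{\chi}(l+a-A)=d_l+O\left(l^{n-2}\right).
$$
The circle action on $X$ has finitely many stabilizers. Each non-trivial element has finite order or no fixed point, so its fixed
locus is clean and of positive codimension. By part 3 of Proposition \ref{prop:trace}, the same trace is
asymptotic to $(2\pi)^{-n}\,\vol(X)\,l^{n-1}$. Now use (\ref{eqn:spheres}).
\end{proof}

\subsection{A cohomological formula for the volume}
\label{sctn:volume}

Let $M$ be a Besse manifold, and let $B=X\times_{S^1}ES^1$ be the Borel construction. Cohomology will have integer
coefficients, unless otherwise stated. Up to homotopy there is a circle bundle $p:X\rightarrow B$, with Euler class
$e\in H^2(B)$ and Gysin sequence
\begin{equation}
\label{eqn:gysin}
H^{j+1}(X)\stackrel{p_!}{\longrightarrow}H^{j}(B)\stackrel{e}{\longrightarrow}H^{j+2}(B)
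\stackrel{p^*}{\longrightarrow}H^{j+2}(X)\stackrel{p_!}{\longrightarrow}H^{j+1}(B).
\end{equation}

Since the action is locally free, $H^*(B;\R)$ is the cohomology of the basic forms on $X$, and $p_!$ is integration over
the circle. Let $\vartheta$ be the canonical contact form of $X$ divided by $T$. It is a connection form, and with a
suitable sign convention $\dd\vartheta$ represents $e$. Orient $X$ by $\vartheta\wedge(\dd\vartheta)^{n-1}$, and define
$$
I:H^{2n-2}(B)\rightarrow\R,\qquad I(\beta)=\int_X\vartheta\wedge\beta.
$$
Let $c\in H^{2n-2}(B)$ be the image under $p_!$ of the positive generator of $H^{2n-1}(X)$. As in \cite{we1} and
\cite{we2}, and in view of (\ref{eqn:spheres}), we have
\begin{equation}
\label{eqn:volume}
I(c)=1,\qquad I\left(e^{n-1}\right)=T^{-n}\,(n-1)!\,\vol(X)=2\,w(M).
\end{equation}

\section{Proof of Theorem \ref{thm:dichotomy}}

\begin{proof}[Proof of Theorem \ref{thm:dichotomy}]
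Set $\mu_k=\sqrt{\Lambda_k}$. Suppose first that the orbit of some $z\in X$ is not closed, and fix $\delta>0$.
Choose a real even $\psi\in \mathcal{C}^\infty_0(\R)$ with $\|\psi'\|_{L^2}<\delta\,\|\psi\|_{L^2}$, and define
$$
\chi=\delta^2\,\psi*\psi+(\psi*\psi)''.
$$
Then
$$
\chi(0)=\delta^2\,\|\psi\|_{L^2}^2-\|\psi'\|_{L^2}^2>0,\qquad
\widehat{\chi}(s)=\left(\delta^2-s^2\right)\widehat{\psi}(s)^2.
$$
In particular, $\widehat{\chi}(s)\le 0$ for $|s|\ge \delta$.

The lengths of closed geodesics are bounded away from zero. Therefore the points fixed by $\phi_t$ for some non-zero
$t\in \mathrm{supp}(\chi)$ form a closed subset of $X$, which does not contain $z$. Choose $P$ with microsupport disjoint
from this set, and with $\sigma_P(z)\neq 0$. Let $(f_j)$ be an orthonormal basis of $L^2(M)$ with $Af_j=\nu_jf_j$.
By (\ref{eqn:trace}), for all $\mu\gg 0$ we have
$$
\sum_j\widehat{\chi}(\mu-\nu_j)\,\|Pf_j\|^2>0,
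$$
and so $|\mu-\nu_j|<\delta$ for some $j$. As $\delta$ is arbitrary, $\mu_{k+1}-\mu_k\rightarrow 0$, and thus
$\mu_k=o(k)$. By part 1 of Proposition \ref{prop:trace},
$$
m_k=O\left(\mu_k^{n-1}\right)=o\left(k^{n-1}\right),
$$
that is, $\dg(M)=0$.

Suppose now that $M$ is Besse, and rescale so that $T=2\pi$. For $k\gg 0$, let $l(k)$ be the index of the cluster
containing $\Lambda_k$. By Lemma \ref{lem:cluster size}, all but finitely many clusters are non-empty. Hence
$l(k)\le k+O(1)$, and
$$
m_k\le d_{l(k)}\le \big(w(M)+o(1)\big)\,\frac{2\,k^{n-1}}{(n-1)!}.
$$
In view of (\ref{eqn:sk}), this gives $\dg(M)\le w(M)$.
\end{proof}

\section{Proof of Theorem \ref{thm:rigidity}}

\begin{proof}[Proof of Theorem \ref{thm:rigidity}]
By Theorem \ref{thm:dichotomy}, $M$ is a Besse manifold and $w(M)>1$. Let $N$ be its universal cover.
In this section $X$, $\phi_t$, $T$, $\alpha$, $B$ and $e$ will refer to $N$. We need to estimate $w(N)$, and we begin
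with the even-dimensional cases.

\begin{lem}
\label{lem:even}
If $N$ is a homotopy sphere of even dimension, then $w(N)\le 1$. If $N$ has the cohomology ring of $\CP^2$, then
$w(N)\le 3$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:even}]
In the first case, the only non-zero cohomology group of $X$ in positive even degree is $H^n(X)=\Z_2$. By
(\ref{eqn:gysin}), $\Z\,e^{n-1}$ has index at most two in $H^{2n-2}(B)$. Thus $2c=r\,e^{n-1}$ for some $r\in \Z$, and
(\ref{eqn:volume}) gives $r\,w(N)=1$.

In the second case $H^2(X)=\pi^*H^2(N)$, $H^4(X)=\Z_3$ and $H^6(X)=0$. By (\ref{eqn:gysin}), $3c=e^2z$ for some
$z\in H^2(B)$. The reversal $\iota$, together with complex conjugation on $ES^1=S^\infty$, induces an involution of
$B$ with $\iota^*e=-e$. Since $\iota^*\vartheta=-\vartheta$ and $n$ is even, $\iota$ preserves the orientation of $X$, and
so $I\circ\iota^*=-I$. Moreover $\iota$ acts trivially on $H^2(X)$, because $\pi\circ\iota=\pi$. Hence
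$z-\iota^*z=r\,e$ for some $r\in\Z$, and
$$
6=I\left(e^2z\right)-I\left(\iota^*(e^2z)\right)=r\,I\left(e^3\right)=2\,r\,w(N).
$$
\end{proof}

For odd-dimensional spheres there is an exact formula.

\begin{lem}
\label{lem:odd}
Suppose that $N$ is a homotopy sphere of dimension $n=2m+1$. Then the groups $H^j(B)$, for even $j>4m$, are finite and
have the same order $R$, and
\begin{equation}
\label{eqn:odd}
w(N)=\frac{\alpha}{2\,(n-1)\,R}.
\end{equation}
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:odd}]
Fix $x\in N$, let $X_x=\pi^{-1}(x)$, and let $\kappa$ be the degree of the map
$$
E:S^1\times X_x\rightarrow N,\qquad E(t,v)=\exp_x(tv).
$$
We first show that
\begin{equation}
\label{eqn:kappa}
\kappa=\frac{\alpha}{n-1}.
\end{equation}
Let $x'\neq x$ be a regular value of $E$. Let $i_1,\ldots,i_r$ be the Morse indices of the geodesics from $x$ to $x'$ of
length less than $T$. As in the proof of Lemma \ref{lem:parity}, the Jacobian of $E$ has sign $(-1)^{i_b}$ at the $b$-th
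of these, so $\kappa=\sum_b(-1)^{i_b}$. All geodesics from $x$ to $x'$ are obtained from them by adding multiples of $T$
to the length. They are non-degenerate, with indices $i_b+k\alpha$ for $k\ge 0$, and $\alpha$ is even. Therefore the sum
of $(-1)^{\mathrm{index}}$ over those of index at most $K$ is $\kappa K/\alpha+O(1)$.

The number of geodesics of any given index is at most $r$. By Morse theory \cite{mi}, the same sum thus differs by $O(1)$
from the alternating sum, up to degree $K$, of the Betti numbers of the based loop space of $S^n$. These Betti numbers
are $1$ in the degrees divisible by the even number $n-1$, and $0$ otherwise. Their alternating sum is $K/(n-1)+O(1)$, which
proves (\ref{eqn:kappa}).

The cohomology of $X$ is $\Z$ in degrees $0$, $2m$, $2m+1$ and $4m+1$, and vanishes otherwise. A generator of $H^{2m}(X)$
restricts to a generator on $X_x$, and $H^{2m+1}(X)$ is generated by the pull-back $u$ of the orientation class of $N$.
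By (\ref{eqn:gysin}), in degrees less than $2m$ the ring $H^*(B)$ agrees with $\Z[e]$, and
$$
H^{2m}(B)=\Z\,e^m\oplus \Z\,y,
$$
where $p^*y$ generates $H^{2m}(X)$. Set $\ell=p_!u\in H^{2m}(B)$. Since $p_!$ is integration over the circle, the
value of $p^*\ell$ on $X_x$ is, up to sign, the degree of $E$. Hence
\begin{equation}
\label{eqn:ell}
\ell=b\,e^m\pm\kappa\,y\qquad\mbox{for some } b\in\Z.
\end{equation}

Again by (\ref{eqn:gysin}), for even $j\ge 2m$ the map $e:H^j(B)\rightarrow H^{j+2}(B)$ is onto. Its kernel is $\Z\,\ell$ for
$j=2m$, it is $\Z\,c$ for $j=4m$, and it is zero otherwise. Choose $z\in H^{2m}(B)$ with $e^mz=c$. Then for even $j>4m$
\begin{equation}
\label{eqn:stable}
H^j(B)\cong H^{2m}(B)/(\Z\,\ell+\Z\,z).
\end{equation}
The homomorphism $\lambda(\cdot)=I(e^m\,\cdot)$ on $H^{2m}(B)$ satisfies $\lambda(\ell)=0$ and $\lambda(z)=1$. As
$\ell\neq 0$, the elements $z$ and $\ell$ are independent, and
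$\lambda=\det(\,\cdot\,,\ell)/\det(z,\ell)$, with determinants taken in the basis $(e^m,y)$. The group
(\ref{eqn:stable}) has order $R=|\det(z,\ell)|$. By (\ref{eqn:volume}) and (\ref{eqn:ell}),
$$
2\,w(N)=\lambda(e^m)=\frac{|\det(e^m,\ell)|}{R}=\frac{\kappa}{R}.
$$
\end{proof}

\begin{lem}
\label{lem:zoll}
If $N$ is a Zoll homotopy sphere, then $\alpha\le 2(n-1)$ and $w(N)\le 1$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:zoll}]
Since $\pi_{n-1}(\mathcal{L}N)\cong\pi_n(N)\neq 0$ and $\pi_{n-1}(N)=0$, the space $\mathcal{L}N$ cannot be obtained
from $N$ by attaching cells of dimension at least $n$. Hence some non-constant closed geodesic has index at most $n-1$. Its
length is $kT$ for some $k\ge 1$. Its index is at least the number of conjugate times in $(0,kT)$, which is
$k\alpha-(n-1)$. Thus $\alpha\le 2(n-1)$. The bound on $w(N)$ follows from Lemmas \ref{lem:even} and \ref{lem:odd}.
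\end{proof}

In dimension three, part 2 of Proposition \ref{prop:besse} is not available, and the following estimate takes its place.
For the Morse theory of Besse metrics on $S^3$, compare \cite{o}.

\begin{lem}
\label{lem:three}
Suppose that $n=3$ and that $N$ is not Zoll. Then $w(N)\le 3/8$. If in addition $\phi_{T/2}$ has no fixed point, then
$w(N)\le 2/9$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:three}]
Here $N$ is a homotopy $3$-sphere. The critical manifolds of the energy at length $L>0$ are the components $C$ of the fixed
locus of $\phi_L$. When it has fixed points, $\phi_L$ has finite order and preserves $\vartheta$, so $C$ is a contact
submanifold of $X$. If $L\in T\Z$, then $C=X$. Otherwise $C$ is a single orbit, or else it is three-dimensional and
$C/S^1$ is a closed orientable surface.

Let $P_C(t)$ be the rational Poincar\'{e} polynomial of $C/S^1$. By part 3 of Proposition \ref{prop:besse}, the sum of
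$t^{\mathrm{ind}(C)}P_C(t)$ over all critical manifolds of positive length is the Poincar\'{e} series of
$H^*_{S^1}(\mathcal{L}N,N;\Q)$. This series is a homotopy invariant, and may be computed with the round metric. There
the $k$-fold great circles have index $4k-2$ and orbit space $S^2\times S^2$. Therefore
\begin{equation}
\label{eqn:perfect}
\sum_{L,\,C}t^{\mathrm{ind}(C)}\,P_C(t)=\sum_{k\ge 1}t^{4k-2}\left(1+t^2\right)^2=t^2+2t^4+2t^6+\cdots.
\end{equation}
In particular, all indices are even and all odd Betti numbers vanish. Thus $C/S^1$ is a sphere if $\dim C=3$. By the proof of
Lemma \ref{lem:odd}, the even Betti numbers of $X/S^1$ are $1,2,1$, so that $P_X(t)=(1+t^2)^2$.

Let us set
$$
\sum_ja_jt^j=\sum_{\dim C=1}t^{\mathrm{ind}(C)},\qquad
\sum_jb_jt^j=\sum_{\dim C=3}t^{\mathrm{ind}(C)}+\left(1+t^2\right)\sum_{C=X}t^{\mathrm{ind}(C)}.
$$
Then (\ref{eqn:perfect}) says that $a_0=b_0=0$, $a_2+b_2=1$, and $a_j+b_j+b_{j-2}=2$ for even $j\ge 4$. Every $a_j$ is even,
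because reversal pairs off the isolated orbits and preserves their index. By induction,
\begin{equation}
\label{eqn:ab}
a_j=0\quad\mbox{and}\quad b_j=1\qquad\mbox{for all even } j\ge 2.
\end{equation}

So the fixed locus of every non-trivial element of $S^1$ has only three-dimensional components. Suppose that $v$ has
stabilizer $\Z_q$ with $q\ge 2$. The components through $v$ of the fixed loci of the non-trivial subgroups of $\Z_q$ all
contain that of $\Z_q$, and have the same dimension, so they coincide. It follows that the points with non-trivial
stabilizer form a disjoint union $Y=Y_1\cup\cdots\cup Y_r$ of closed $3$-manifolds, with $r\ge 1$. On $Y_i$ the stabilizer is
a fixed group $\Z_{q_i}$, and $Y_i/S^1=S^2$.

We can now compute $\alpha$ and $R$. The index of a closed geodesic differs by a bounded amount from its number of
conjugate times, so at length $L$ it is $\alpha L/T+O(1)$. In each interval of lengths $(kT,(k+1)T]$, the manifold $Y_i$
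occurs $q_i-1$ times as a critical manifold, and $X$ occurs once. Hence
$$
\sum_{j\le K}b_j=\frac{K}{\alpha}\left(2+\sum_i(q_i-1)\right)+O(1).
$$
By (\ref{eqn:ab}) this equals $K/2+O(1)$, and so $\alpha=4+2\sum_i(q_i-1)$.

The action is free off $Y$, so $H^j_{S^1}(X,Y)=H^j(X/S^1,Y/S^1)=0$ for $j>4$. Thus
$H^j(B)\cong\bigoplus_iH^j_{S^1}(Y_i)$ for $j>4$. The Borel construction of $Y_i$ fibres over $S^2$ with fibre
$B\Z_{q_i}$. The Serre spectral sequence is concentrated in even degrees and therefore degenerates, so that
$H^j_{S^1}(Y_i)$ has order $q_i^2$ for even $j\ge 4$. Hence $R=q^2$, where $q=\prod_iq_i\ge 2$.

Since $\sum_i(q_i-1)\le q-1$, formula (\ref{eqn:odd}) yields
$$
w(N)=\frac{2+\sum_i(q_i-1)}{2\,q^2}\le \frac{q+1}{2\,q^2}\le \frac38.
$$
If $\phi_{T/2}$ has no fixed point, every $q_i$ is odd. Then $q\ge 3$ and $w(N)\le 2/9$.
\end{proof}

We now go through the two alternatives of Lemma \ref{lem:cover}.

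Suppose that A) holds, so that $w(N)\ge w(M)>1$. By part 2 of Proposition \ref{prop:besse} and Lemmas \ref{lem:zoll} and
\ref{lem:three}, $N$ is not a homotopy sphere. By part 1 of the same Proposition, $N$ has one of the cohomology rings in
case 2 of the Theorem. If $n=4$, Lemma \ref{lem:even} gives $\dg(M)\le w(M)\le w(N)\le 3$.

Suppose that B) holds. Then $N$ is a homotopy sphere, $|\pi_1(M)|$ is even, and $\phi_{T/2}=\dd\sigma$ has no fixed point.
If $N$ were not Zoll we would have $n=3$, and Lemma \ref{lem:three} would give
$$
w(M)=\frac{8\,w(N)}{|\pi_1(M)|}\le \frac{8}{9},
$$
a contradiction. So $N$ is Zoll, and Lemma \ref{lem:zoll} applies.

Rescale so that $T=2\pi$. For all $x\in N$, $v\in X_x$ and $s\in\R$ we have
\begin{equation}
\label{eqn:refocus}
\exp_x\big((\pi-s)\,v\big)=\exp_{\sigma(x)}\big(-s\,\dd\sigma(v)\big).
\end{equation}
Thus both $\pi$ and $2\pi$ are conjugate times of multiplicity $n-1$. Since $\alpha\le 2(n-1)$, there is no conjugate time in
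$(0,\pi)$. Let $S$ be the closed ball of radius $\pi$ in $T_xN$, with its boundary collapsed to a point. Then $\exp_x$
induces a map $S\rightarrow N$. It is a local homeomorphism on the open ball, and by (\ref{eqn:refocus}) also at the collapsed
point. It is therefore a covering, and a homeomorphism because $N$ is simply connected. Hence the injectivity radius of $N$ is
$\pi$.

Berger's inequality \cite{bg} states that a closed $n$-manifold of injectivity radius $\pi$ has volume at least
$\vol(S^n)$, with equality only for the unit round sphere. As $w(N)\le 1$, the manifold $N$ is round, and $M$ has constant
curvature one.

The eigenvalues of $M$ are then among the numbers $k(k+n-1)$, whose gaps tend to infinity. Hence each cluster of $M$ of large
index consists of exactly one distinct eigenvalue. In the notation of the proof of Theorem \ref{thm:dichotomy}, this means that
$l(k)=k+O(1)$ and $m_k=d_{l(k)}$ for $k\gg 0$. By Lemmas \ref{lem:cluster size} and \ref{lem:cover},
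$$
\dg(M)=w(M)=\frac{2^n}{|\pi_1(M)|}.
$$
This is case 1 of the Theorem.
\end{proof}

\section{Proof of Theorem \ref{thm:projective}}

\begin{proof}[Proof of Theorem \ref{thm:projective}]
By (\ref{eqn:sk}), the hypothesis reads
\begin{equation}
\label{eqn:hypothesis}
m_k=\frac{2^n}{(n-1)!}\left(k+\frac{n-1}{4}\right)^{n-1}+o\left(k^{n-2}\right).
\end{equation}
In particular $\dg(M)=2^{n-1}>1$, so $M$ is Besse and Theorem \ref{thm:rigidity} applies. In case 1 of that Theorem,
$M$ has constant curvature and $|\pi_1(M)|=2$, so $M$ is homothetic to the round $\RP^n$.

In case 2, $n$ is even and the universal cover is not a homotopy sphere. Alternative A) of Lemma \ref{lem:cover} then
holds, and $\alpha=\alpha(M)$ is even. To exclude this case, we shall show that (\ref{eqn:hypothesis}) forces $\alpha$ to be
odd when $n$ is even.

Let us rescale $M$ to have period $2\pi$, and adopt the notation of \S \ref{sctn:clusters}. For $l\gg 0$, let $\Lambda_{k_l}$
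be the least eigenvalue in the $l$-th cluster, so that
$$
d_l=\sum_{k_l\le k<k_{l+1}}m_k.
$$
Define $j>0$ by $w(M)=2^{n-1}j^n$.

\begin{lem}
\label{lem:integer}
The number $j$ is an integer, and there is $r\in\Z$ such that $k_l=j\,l+r$ for $l\gg 0$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:integer}]
Count the eigenvalues below the $l$-th cluster, with multiplicity, first by (\ref{eqn:hypothesis}) and then by Lemma
\ref{lem:cluster size}. We get $2^nk_l^n/n!\sim 2\,w(M)\,l^n/n!$, that is, $k_l\sim j\,l$. So all the multiplicities in the
$l$-th cluster are asymptotic to $2^n(j\,l)^{n-1}/(n-1)!$, while $d_l\sim 2^nj^n\,l^{n-1}/(n-1)!$. Therefore the integers
$k_{l+1}-k_l$ converge to $j$.
\end{proof}

Summing (\ref{eqn:hypothesis}) over $j\,l+r\le k\le j\,l+r+j-1$, we obtain
\begin{equation}
\label{eqn:two terms}
d_l=\frac{2\,w(M)}{(n-1)!}\,(l+\beta)^{n-1}+o\left(l^{n-2}\right),
\end{equation}
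where
\begin{equation}
\label{eqn:beta}
j\,\beta=r+\frac{j-1}{2}+\frac{n-1}{4}.
\end{equation}

\begin{lem}
\label{lem:shift}
We have $\beta=\alpha/4$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:shift}]
Recall that $a=\alpha/4$. As $t\rightarrow 0^+$, the heat trace satisfies
$\tr\,e^{-t^2\Delta}=C_0\,t^{-n}+O(t^{2-n})$ for some constant $C_0$. By (\ref{eqn:clusters}), replacing each eigenvalue by
the centre of its cluster changes each term by a factor $1+O(t^2)$. The finitely many eigenvalues below a fixed cluster
$l_0\gg 0$ contribute $O(1)$. Hence
\begin{equation}
\label{eqn:heat}
\sum_{l\ge l_0}d_l\,e^{-t^2(l+a)^2}=C_0\,t^{-n}+O\left(t^{2-n}\right).
\end{equation}
On the other hand, (\ref{eqn:two terms}) may be written as
$$
d_l=\frac{2\,w(M)}{(n-1)!}\,\Big[(l+a)^{n-1}+\big((n-1)\,(\beta-a)+o(1)\big)\,(l+a)^{n-2}\Big].
$$
The function $f(x)=x^{n-1}e^{-t^2x^2}$ satisfies $\int_0^{+\infty}|f''|=O(t^{2-n})$. The midpoint rule, and a comparison with
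Riemann sums, therefore give
\begin{eqnarray*}
\sum_{l\ge l_0}(l+a)^{n-1}\,e^{-t^2(l+a)^2}&=&C_1\,t^{-n}+O\left(t^{2-n}\right),\\
\sum_{l\ge l_0}(l+a)^{n-2}\,e^{-t^2(l+a)^2}&=&\big(C_2+o(1)\big)\,t^{1-n},
\end{eqnarray*}
with $C_1,\,C_2>0$. Since there is no term of order $t^{1-n}$ in (\ref{eqn:heat}), we conclude that $\beta=a$.
\end{proof}

By Lemma \ref{lem:shift} and (\ref{eqn:beta}),
$$
j\,\alpha=4r+2(j-1)+n-1.
$$
If $n$ is even, the right hand side is odd, and so $\alpha$ is odd. This rules out case 2 of Theorem \ref{thm:rigidity}, and
proves Theorem \ref{thm:projective}.
\end{proof}

\end{document}
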